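# Integrality of the Hecke algebra parameters of Bernstein blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig conjectured that the affine Hecke algebra of a Bernstein block has integer labels, and that these labels already occur for unipotent representations. Aubert and Xu verified this for $G_2$. We prove the first assertion for every reductive group over every non-archimedean local field. We prove the second for all classical groups, including the quaternionic forms, and for all simply laced components in any group. In particular, the whole conjecture holds for every block supported on a maximal Levi subgroup. There is no restriction on the residue characteristic or on ramification.

## 1. Introduction

### The conjecture

Let $F$ be a non-archimedean local field whose residue field has order $q$ and characteristic $p$. Let $G$ be a connected reductive $F$-group, identified with its group of points. Fix a Bernstein block $[M,\sigma]_G$, and let $\mathcal O$ be the set of unramified twists of $\sigma$.

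Each indivisible root $\alpha$ of the split centre $A_M$ defines a Levi subgroup $M_\alpha$ in which $M$ is maximal. By Silberger's formula ([Si]; see [So2, §1]), the reciprocal of the Harish-Chandra function $\mu^{M_\alpha}$ on $\mathcal O$ is a constant multiple of $\Phi_{a,b}(X_\alpha)$, where

$$\Phi_{a,b}(X)=\frac{(1-aX)(1-X/a)(1+bX)(1+X/b)}{(1-X^2)^2},\qquad a\ge b\ge1 .$$

Here $X_\alpha(\sigma_1\otimes\chi)=\chi(h_\alpha)$ for a suitable unitary $\sigma_1\in\mathcal O$ and $h_\alpha\in M$. The $h_\alpha$ with $a>1$ form a root system $\Sigma_{\mathcal O}$. The case $b>1$ occurs only for short roots in components of type $B_n$, $n\ge1$. The *labels* of $\alpha$ are the real numbers defined by

$$Q:=ab=q^{\lambda(\alpha)},\qquad Q^*:=a/b=q^{\lambda^*(\alpha)}.$$

They are the labels of the affine Hecke algebra of the block [So1]. Lusztig's conjecture ([L1, 1(a)]; see [So2, Conjecture A]) has two parts.

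* **(I)** All labels are integers.
* **(II)** On each irreducible component of $\Sigma_{\mathcal O}$, the labels are a positive integer multiple of those of a unipotent block [L2].

The multiple accounts for restriction of scalars; Lusztig allows any power of $p$ as base. Since $\Phi_{a,a}(X)=\Phi_{a^2,1}(X^2)$, a root with labels $(n,0)$ can be doubled to a root with labels $(n,n)$. In (II) we do not distinguish these two presentations.

### Previous results

Aubert and Xu [AX] construct a conditional Langlands correspondence for Bernstein blocks, compare regular blocks with depth-zero blocks, and prove Lusztig's conjecture for $G_2$ by computing the labels for its maximal Levi subgroups. The first two results have been extended under tameness hypotheses [AFMO, SX, Mi]. This paper extends the third. The best previous results that I know are these.

* Solleveld [So2] treats principal series of quasi-split groups, inner forms of type $A$, and the types $G_2,F_4,E_6,{}^3D_4$, as well as components of type $F_4$. Using Mœglin's endoscopic classification, he also treats pure inner forms of classical groups. He leaves open the quaternionic classical groups, $E_7$ and $E_8$.
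* Ohara [Oh], building on [AFMO], treats depth-zero blocks and blocks with a Kim–Yu type. This covers all blocks if $G$ splits over a tame extension and $p$ does not divide the order of the Weyl group.

For small $p$, these results leave even the rationality of the labels open, already when $M$ is maximal.

### New results

**Theorem A.** *For every $F$, every $G$ and every Bernstein block, all labels $\lambda(\alpha),\lambda^*(\alpha)$ are integers.*

Call a simple group *classical* if it has type $A,B,C$ or $D$ and is not a triality form.

**Theorem B.** *Let $\Sigma$ be a component of $\Sigma_{\mathcal O}$ that lies in a classical simple factor of $G$ and is not simply laced. In suitable coordinates its roots are proportional to $\pm e_i\pm e_j$ and $\pm e_i$, where the roots $\pm e_i\pm e_j$ have a single nonzero label $f$ and*
$$f\mid 2\lambda(e_i),\qquad f\mid 2\lambda^*(e_i).$$

**Theorem C.** *Let $n>0$ be a label, with $(q,n)\neq(2,3)$. Then $[\mathbb Q(e^{\pi i/n}):\mathbb Q]$ is at most the absolute rank of $G$. If $G$ is an inner form of a split group, then $2n$ divides a degree of the absolute Weyl group.*

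Thus only finitely many labels occur in a given rank, uniformly in $F$. The nonzero labels lie in $\{1,\dots,7,9\}$ for $E_7$ and in $\{1,\dots,7,9,10,12,15\}$ for $E_8$. The maxima $9$ and $15$ are attained by unipotent blocks [L2].

**Corollary D.** *Assertions (I) and (II) hold for all classical groups. In any group, they hold for all simply laced components, including those of rank one. In particular they hold whenever $M$ is a maximal Levi subgroup.*

*Proof.* A simply laced component of rank at least two has a single label. By Theorem A, this is a multiple of the label $1$ of a split Iwahori block.

In types $B_n$ and $C_n$, unipotent blocks realise the label $1$ or $2$ on $\pm e_i\pm e_j$ together with arbitrary integer labels on $\pm e_i$ ([L2]; [So2, Table 1]). Passing to the Levi subgroup of $e_i$, they realise every integer pair in rank one. In Theorem B, dividing by $f$ (if $f$ is odd) or $f/2$ (if $f$ is even) gives labels on this list. ∎

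I do not prove (II) for components of exceptional groups that are not simply laced. Given [So2, Oh], the cases still open are components of type $B_n,C_n$ ($n\ge2$) or $G_2$ in groups of type $E_7,E_8$ with $p\le7$. Theorem C leaves finitely many possibilities there.

### Method

We show that $Q$ and $Q^*$ are $\ell$-adic units for all $\ell\ne p$ (§3) and are rational (§4). Hence they are powers of $p$. A congruence for the Plancherel measure modulo $q-1$ then makes them powers of $q$ (§5).

Section 3 follows Dat's idea of $\ell$-adic discrete series [Da]. Its deep input is [DHKM], which rests on work of Fargues and Scholze. Section 4 uses the residue description of formal degrees (Shahidi, Heiermann) and the lattice argument of DeGeorge and Wallach. Section 5 is modelled on Serre's invariant modulo $q-1$ of a $p$-adic manifold. Section 6 adapts the Smith theory of Treumann and Venkatesh [TV].

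By [So2, Theorem D], every block in positive characteristic has the same root system and parameters as a block of the corresponding group over a close $p$-adic field. **We therefore assume $\operatorname{char}F=0$.**

## 2. Intertwining operators as formal series

See [Da, MT] for other treatments over coefficient rings.

Let $P=MN$ be a maximal parabolic subgroup of $G$, with opposite $P^-=MN^-$. Put $\delta(m)=|\det(\operatorname{Ad}m\mid\mathfrak n)|_F$. Fix a homomorphism $\nu:M\to\mathbb Z$ that is a positive multiple of $-\log\delta$. We also allow $M=G$, with any $\nu$; the operators below are then the identity. We identify unipotent groups with their Lie algebras by $\exp$, and use Haar measures giving $\mathfrak o_F$-lattices volume in $q^{\mathbb Z}$.

Let $R$ be a commutative $\mathbb Z[1/p]$-algebra and $W$ a smooth $R[M]$-module. Let $m\in M$ act on $W[z^{\pm1}]$ by $z^{\nu(m)}m$. Using unnormalised induction, put

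$$I(W)=\operatorname{Ind}_P^G W[z^{\pm1}],\qquad I^-(W)=\operatorname{Ind}_{P^-}^G\delta^{-1}W[z^{\pm1}].$$

Each element of $C_c^\infty(N^-,W[z^{\pm1}])$ extends uniquely to a section in $I(W)$ supported in $PN^-$. We call these *standard sections*. Their $G$-translates span $I(W)$. Define

$$J\varphi(g)=\int_{N^-}\varphi(n^-g)\,dn^-,\qquad J^-\varphi'(g)=\int_N\varphi'(ng)\,dn$$

for $\varphi\in I(W)$ and $\varphi'\in I^-(W)$. These are series in $W((z))$ and $W((z^{-1}))$ respectively. Indeed, $\nu$ of the Iwasawa $M$-component of $n^-$ tends to $+\infty$ as $n^-\to\infty$ [Wa, II.3]. So each coefficient of the integrand is locally constant and compactly supported.

For $r,u\in R[z^{\pm1}]$, say that $W$ *satisfies* $\mathsf P(r,u)$ if

$$rJ\,I(W)\subset I^-(W),\qquad rJ^-I^-(W)\subset I(W),\qquad (rJ^-)(rJ)=u .$$

This property passes to subquotients, because induction is exact. If $R$ is a field, $W\ne0$ and $r\neq0$, then $j_W:=u/r^2\in R(z)$ is independent of the pair $(r,u)$.

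Suppose that $R=\mathbb C$ and $W$ is irreducible supercuspidal. By [Wa, IV.1.1, IV.3, V.2], some $\mathsf P(r,u)$ with $r\ne0$ holds, and $j_W$ is a multiple of $\mu^G(\delta^{-1/2}W\otimes z^\nu)^{-1}$. Nothing is lost by using only the characters $z^\nu$, since every unramified character of $M$ is one of these times an unramified character of $G$. Thus

$$j_W=j_0\,\Phi_{a,b}(cz^k),\qquad j_0,c\in\mathbb C^\times,\quad k\in\mathbb Z_{>0}. \tag{1}$$

We have used $\Phi_{a,b}(X)=\Phi_{a,b}(1/X)$ to orient $X=X_\alpha$ so that $k>0$. If $a=1$, we take $c=k=1$.

**Lemma 1.** *Let $G'\to G$ have central kernel and normal image containing $N$. Let $W'$ be an irreducible constituent of the pullback of $W$ to the preimage of $M$. Then $j_{W'}=j_W$, and $W,W'$ have the same set of nonzero labels.*

*Proof.* The flag varieties and unipotent radicals agree. Pullback therefore identifies the induced modules and the integrals, so $j_{W'}=j_W$.

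If $a=b>1$, double the root; this preserves the set of nonzero labels. We may thus assume that $a>b$ or that $j_W$ is constant. If $a>b$, then $k$ is the number of zeros of (1) of largest modulus. The poles determine $|c|$, and the moduli of the zeros then determine $a$ and $b$. ∎

For a prime $\ell\ne p$, fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$. Extend $|\cdot|_\ell$ to $\mathbb C(z)$ by the Gauss norm. Call $W$ *integral* if it has an $M$-stable free $\overline{\mathbb Z}_\ell$-lattice $\mathcal L$. For supercuspidal $W$, this holds exactly when $A_M$ acts by units [Vi, II.4.12].

In that case, scale $r$ so that $|r|_\ell=1$. The integrals preserve $\mathcal L$, so $|u|_\ell\le1$ and $\mathcal L$ satisfies $\mathsf P(r,u)$. Hence $\overline W=\mathcal L\otimes\overline{\mathbb F}_\ell$ satisfies $\mathsf P(\bar r,\bar u)$.

## 3. The parameters are $\ell$-adic units

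By the *simple case* we mean that $G$ is $F$-simple and simply connected, $M$ is maximal, and $a>1$. Then $X:\mathcal O\to\mathbb C^\times$ is bijective. Write $\sigma_x$ for the point with coordinate $x$, $I_x$ for its normalised induction, and $\Phi=\Phi_{a,b}$. Fix $t\in A_M$ strictly contracting $N$. We use the following standard facts [Ca, Si].

* **(R1)** The nontrivial element of $N_G(M)/M$ inverts $A_M$ and sends $\sigma_x$ to $\sigma_{1/x}$. Hence $\sigma_x(t)=\epsilon x^h$ for a sign $\epsilon$ and an integer $h>0$. The representation $\sigma_x$ is unitary if and only if $|x|=1$.
* **(R2)** The normalised Jacquet module of $I_x$ along $P$ has factors $\sigma_x$ and $\sigma_{1/x}$. If $\Phi(x)=0$, then $I_x$ has an irreducible subquotient $\pi_x$ with Jacquet module $\sigma_x$. The discrete series in the block are the $\pi_y$ with $y\in Y$, where $Y$ consists of $1/a$ and, if $b>1$, of $-1/b$.
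* **(R3)** Let $K$ be a compact open subgroup with Iwahori factorisation, with idempotent $e_K$. For admissible $\pi$, the nonzero eigenvalues of $\pi(e_Kte_K)$, with multiplicities, are those of $t$ on $(\pi_N)^{K\cap M}$. The same holds for every standard parabolic subgroup. The map $t'\mapsto e_Kt'e_K$ is multiplicative on weakly contracting elements of a maximal split torus.

We also use two deeper theorems.

* An irreducible $\overline{\mathbb Q}_\ell$-representation has an admissible stable lattice if and only if its supercuspidal support does [DHKM, Corollary 1.6].
* The parabolic induction of the generic unramified twist of an irreducible $\overline{\mathbb F}_\ell$-representation is absolutely irreducible [Da]. Dat assumes that a cocompact lattice exists, which holds in characteristic zero [BH].

**Proposition 2.** *If $W$ is integral, then $a,b,c,j_0$ in (1) are $\ell$-adic units.*

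*Proof.* The claim for $a,b,c$ says that the zeros and poles of $j_W$ are units. By Lemma 1 we may assume that we are in the simple case. Since $\delta^{-1/2}W=\sigma_c$, (R1) shows that $c$ is a unit.

Let $\Phi(x)=0$. Replacing $x$ by $1/x$ if necessary, assume $|x|_\ell\le1$. For each maximal standard parabolic subgroup $P_i=M_iN_i$, choose $t_i\in A_{M_i}$ strictly contracting $N_i$, taking $t$ when $P_i=P$. The Cartan decomposition gives a compact set $\Omega$ with

$$G=\bigcup_{m_i\ge0}\Omega\Big(\prod_i t_i^{m_i}\Big)\Omega .$$

Since $P$ is conjugate to $P^-$, we have $(\pi_x)_{N_i}=0$ unless $P_i=P$. By (R3), the commuting finite-rank operators $\pi_x(e_Kt_ie_K)$ therefore have eigenvalues in $\{0,\epsilon\,\delta(t)^{1/2}x^h\}$. These eigenvalues are $\ell$-integral, so the monomials in these operators are $\ell$-adically bounded. Taking $K$ small enough for the vectors involved, we see that every matrix coefficient of $\pi_x$ is $\ell$-adically bounded.

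Realise $\pi_x$ over a finite extension of $\mathbb Q_\ell$ [Vi, II.4], and fix a smooth functional $v^\vee\neq0$. The vectors $v$ with $|\langle gv,v^\vee\rangle|_\ell\le1$ for all $g$ form an admissible stable lattice. By [DHKM], $\sigma_x$ is integral, so $x$ is a unit. Thus $a$ and $b$ are units.

Return to general $G$. We now have $|j_0|_\ell=|u|_\ell$, so it remains to show that $\bar u\ne0$. Let $\tau$ be an irreducible subquotient of $\overline W$. The operators $\bar rJ$ and $\bar rJ^-$ for $\tau$ are nonzero, as one sees on standard sections. Over $\overline{\mathbb F}_\ell(z)$, both $I(\tau)$ and $I^-(\tau)$ are irreducible by [Da]. Indeed, after a field extension, $z^\nu$ differs from the generic unramified character by a character of $G$. So the composite $\bar u$ is nonzero. ∎

## 4. The parameters are rational

In this section we are in the simple case. Take $W=\delta^{1/2}\sigma_1$, which is integral for every $\ell\ne p$ and has $c=1$. Choose the Haar measure on $M$ so that open pro-$p$ subgroups have volume in $p^{\mathbb Z}$. Give $G$ the Haar measure that is $\delta(m)^{-1}dn\,dm\,dn^-$ on $NMN^-$; it has the same property.

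The Plancherel measure of $M$ on the circle $\{\sigma_x:|x|=1\}$ is $\kappa\,dx/(2\pi ix)$ for some $\kappa>0$. Put $C=\kappa/j_0$. For $\phi\in C_c^\infty(G)$ belonging to our block, the Plancherel formula [Wa, VIII.1.1] reads

$$\phi(1)=\frac C2\oint_{|x|=1}\frac{\operatorname{tr}I_x(\phi)}{\Phi(x)}\frac{dx}{2\pi ix}+\sum_{y\in Y}d_y\operatorname{tr}\pi_y(\phi), \tag{2}$$

where $d_y$ is the formal degree of $\pi_y$. Write $d_+=d_{1/a}$ and $d_-=d_{-1/b}$, with $d_-=0$ if $b=1$. Let

$$d_0=\frac C2\oint_{|x|=1}\frac{dx}{2\pi ix\,\Phi(x)}$$

be the mass of the continuous part.

Choose $K$ as in (R3) with $\sigma_1^{K\cap M}\ne0$. Let $e\in C_c^\infty(G)$ be the component of the idempotent $e_K$ in our block.

**Lemma 3.** *We have*

$$d_0=\frac C{Q+1},\qquad d_++d_-=C\,\frac{Q-1}{Q+1},\qquad d_+-d_-=C\,\frac{Q^*-1}{Q^*+1}\ \ \text{if }a>b. \tag{3}$$

*Proof.* Put $R_y=-\operatorname{Res}_{x=y}\frac1{x\Phi(x)}$. Direct calculation gives

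$$R_{1/a}=\frac{QQ^*-1}{(Q+1)(Q^*+1)},\qquad R_{-1/b}=\frac{Q-Q^*}{(Q+1)(Q^*+1)}.$$

Their sum is $(Q-1)/(Q+1)$ and their difference is $(Q^*-1)/(Q^*+1)$. Since $\Phi(0)=1$, the residue theorem gives the formula for $d_0$.

Apply (2) to $\phi_n=e\,t^n e$. Since $e$ has compact support, $\phi_n(1)=e(t^{-n})=0$ for large $n$. By (R1)–(R3), the traces of $\phi_n$ on $I_x$ and $\pi_y$ are $x^{hn}+x^{-hn}$ and $y^{hn}$, up to a common nonzero factor. Using $\Phi(x)=\Phi(1/x)$ and taking residues, we get

$$\sum_{y\in Y}(d_y-CR_y)\,y^{hn}=0\qquad(n\gg0).$$

If $a>b$, the elements of $Y$ have distinct moduli, so $d_y=CR_y$. If $a=b$, taking $n$ even gives $\sum d_y=C\sum R_y$. ∎

**Proposition 4.** *$Q$ and $Q^*$ are nonnegative integer powers of $p$.*

*Proof.* By Schneider and Stuhler [SS, §III.4], the formal degree of a discrete series $\pi$ is

$$d(\pi)=\sum_{\mathcal F}(-1)^{\dim\mathcal F}\,\frac{\dim\pi^{U_{\mathcal F}}}{\operatorname{vol}(G_{\mathcal F})}. \tag{4}$$

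Here $\mathcal F$ runs over the faces of a chamber of the building, $G_{\mathcal F}$ is the parahoric subgroup, and $U_{\mathcal F}$ is a suitable open subgroup of it. Hence $d_\pm\in\mathbb Q$.

Next we show that $e(1)\in\mathbb Q$. By [BH] there is a discrete subgroup $\Gamma$ with $G=\Gamma\Omega$ for some compact set $\Omega$. The group $\Gamma$ is finitely generated and linear, hence residually finite. Choose a normal subgroup $\Gamma'$ of finite index that contains no nontrivial element of the finite set $\Gamma\cap\Omega\,\operatorname{supp}(e)\,\Omega^{-1}$. Then

$$\operatorname{tr}\big(e\mid L^2(\Gamma'\backslash G)\big)=\int_{\Gamma'\backslash G}\sum_{\gamma\in\Gamma'}e(g^{-1}\gamma g)\,dg=\operatorname{vol}(\Gamma'\backslash G)\,e(1).$$

The left side is the rank of an idempotent, and the volume is rational. So $e(1)\in\mathbb Q$.

Now (2) gives $e(1)=d_0\dim I_1^K+\sum_y d_y\dim\pi_y^K$, so $d_0\in\mathbb Q$. By (3), $Q=1+(d_++d_-)/d_0$ is rational. Then so is $C$, and so is $Q^*$, which equals $1$ if $a=b$. Both $Q$ and $Q^*$ are at least $1$, and by Proposition 2 they are units at every $\ell\ne p$. ∎

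## 5. A congruence modulo $q-1$

**Proposition 5.** *In the setting of §2, let $W$ be irreducible, supercuspidal and integral. Then $|j_W-1|_\ell\le|q-1|_\ell$.*

*Proof.* We use induction on $\dim N$. If $N=1$, then $j_W=1$.

Let $\omega:\mathbb G_m\to G_{\rm ad}$ be the sum of the fundamental coweights of the absolute simple roots outside $M$. It is defined over $F$ and centralises $M$. Its weights on $\mathfrak n$ are positive and include $1$. Let the group $\Theta=\mu_{q-1}(F)$, of order $q-1$, act on $G$ through $\omega$.

For $\zeta\in\Theta$, let $G_\zeta$ be the identity component of the fixed group of $\zeta$. It is reductive, with opposite parabolic subgroups $MN^\zeta$ and $M(N^-)^\zeta$. The split centre of $M/Z(G)$ has rank one. So either $G_\zeta=M$, or $M$ is maximal in $G_\zeta$ and the modulus character is a positive power of $\delta$. Thus §2 applies to $(G_\zeta,M,\nu,W)$.

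Choose one $r$ with $|r|_\ell=1$ such that $\mathsf P(r,u_\zeta)$ holds for every $G_\zeta$. We claim that

$$\sum_{\zeta\in\Theta}u_\zeta\equiv0\pmod{(q-1)\overline{\mathbb Z}_\ell[z^{\pm1}]}. \tag{5}$$

Let $v$ be a basis vector of $\mathcal L$. Let $\varphi$ be the standard section equal to $v$ on an $\omega$-graded lattice in $\mathfrak n^-$ and zero elsewhere on $N^-$. As a function on $G$, it is $\Theta$-invariant. Fix $i\in\mathbb Z$, and for $(y,x)\in\mathfrak n^-\oplus\mathfrak n$ put

$$\psi(y,x)=\text{the coefficient of }z^i\text{ in }r^2\varphi(\exp y\,\exp x).$$

This function is $\mathcal L$-valued, locally constant and $\Theta$-invariant. Apply $\mathsf P(r,u_\zeta)$ to $\varphi|_{G_\zeta}$ and evaluate at $1$. The $i$-th coefficient $u_{\zeta,i}$ of $u_\zeta$ satisfies

$$u_{\zeta,i}\,v=\int_{\mathfrak n^\zeta}\Big(\int_{(\mathfrak n^-)^\zeta}\psi(y,x)\,dy\Big)dx .$$

The inner integral has compact support in $x$, because it is a coefficient of a section in $I^-(W)$ for $G_\zeta$. For $x$ in a compact set, the support in $y$ is uniformly bounded.

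So we may choose first a large graded lattice in $\mathfrak n$ and then one in $\mathfrak n^-$, with direct sum $L$, such that $u_{\zeta,i}v=\int_{L^\zeta}\psi$ for all $\zeta$. Choose $s$ such that $\psi|_L$ factors through the finite set $S=L/\varpi^sL$, where $\varpi$ is a uniformiser. Since $\Theta$ injects into the residue field, $S^\zeta=L^\zeta/\varpi^sL^\zeta$. The volume of $\varpi^sL^\zeta$ is a power of $q$, hence congruent to $1$. Therefore, modulo $(q-1)\mathcal L$,

$$\sum_\zeta u_{\zeta,i}\,v\equiv\sum_\zeta\sum_{w\in S^\zeta}\psi(w)=\sum_{w\in S}|\operatorname{Stab}_\Theta(w)|\,\psi(w)=(q-1)\sum_{w\in S/\Theta}\psi(w)\equiv0.$$

This proves (5).

For $\zeta\ne1$ we have $\dim N^\zeta<\dim N$, because the weight $1$ occurs. By induction, $u_\zeta\equiv r^2$ for these $\zeta$. Hence $u_1\equiv-(q-2)r^2\equiv r^2$. ∎

### Proof of Theorem A

By Lemma 1, applied to $M_\alpha$, we may work in the setting of §4. Let $\ell$ divide $q-1$, and put $\varepsilon=|q-1|_\ell<1$ and $X=z^k$. Multiply the inequality of Proposition 5 by $(1-X^2)^2$, which has norm $1$. The constant term gives $|j_0-1|_\ell\le\varepsilon$. Hence $|\Phi(X)-1|_\ell\le\varepsilon$.

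Put $A=Q^{1/2}-Q^{-1/2}$ and $B=(Q^*)^{1/2}-(Q^*)^{-1/2}$. Expanding,

$$(1-X^2)^2\,(1-\Phi(X))=AB\,(X+X^3)+(A^2+B^2)\,X^2 .$$

So $|AB|_\ell\le\varepsilon$ and $|A^2+B^2|_\ell\le\varepsilon$. It follows that $|A^2|_\ell,|B^2|_\ell\le\varepsilon$: use the first inequality if $|A|_\ell=|B|_\ell$, and the second otherwise. This holds for every $\ell\mid q-1$, so

$$q-1\ \text{ divides both }\ (Q-1)^2\ \text{ and }\ (Q^*-1)^2 .$$

Write $q=p^s$ and, by Proposition 4, $Q=p^m$. Put $g=\gcd(s,m)$. Since $\gcd(p^s-1,p^m-1)=p^g-1$, the number $p^s-1$ divides $(p^g-1)^2$. If $g<s$, then $2g\le s$ and $0<(p^g-1)^2<p^s-1$, which is impossible. So $s\mid m$, and $Q$ is a power of $q$. The same argument applies to $Q^*$. ∎

### Proof of Theorem C

Again we may work in the setting of §4. This replaces the Weyl group by a subgroup, and it preserves the property of being an inner form of a split group. The case $n=1$ is trivial. For $n\ge2$, Zsigmondy's theorem gives an odd prime $\ell\ne p$ modulo which $q$ has order $2n$. In particular $\ell\mid q^n+1$.

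We first show that $1/C$ is $\ell$-integral. Take $v$ in a lattice of $\sigma_1$, and a smooth functional $v^\vee$ that is integral on the lattice and has $\langle v,v^\vee\rangle=1$. Let $M^1$ be the subgroup generated by the compact subgroups of $M$. Put $\phi(m)=\langle\sigma_1(m^{-1})v,v^\vee\rangle$ on $M^1$, and $\phi=0$ elsewhere.

The function $\phi$ has compact support. It acts by zero on irreducible representations outside $\mathcal O$, and it has the same trace on every $\sigma_x$. The Plancherel formula for $M$ gives $1=\kappa\operatorname{tr}\sigma_1(\phi)$. This trace is $\ell$-integral because $\sigma_1(\phi)$ preserves the lattice. So $1/C=j_0/\kappa$ is $\ell$-integral.

Suppose that $G$ has no element of order $\ell$. Then the volumes in (4) are $\ell$-adic units, so $d_\pm$ are $\ell$-integral. By (3), $(q^n-1)/(q^n+1)$ is $\ell$-integral, a contradiction.

So $G$ has an element of order $\ell$. It lies in a maximal $F$-torus $T$, and gives a nonzero Galois-fixed vector in $X_*(T)\otimes\mu_\ell$. A Frobenius lift therefore acts on $X_*(T)$ by an automorphism $w$ of finite order that has the eigenvalue $q^{-1}$ modulo $\ell$. Hence some power of $w$ has a primitive $2n$-th root of unity as an eigenvalue. This gives the bound by the rank.

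For an inner form of a split group, $w$ lies in the Weyl group of the original group. Then $2n$ divides one of its degrees, by [Sp, Theorem 3.4]. ∎

## 6. Descent to a centraliser

Return to the setting of §2. Let $\zeta\in M$ have prime order $\ell\ne p$, and assume that $H=Z_G(\zeta)$ is connected. Write $M_H,N_H,N_H^-$ for the centralisers of $\zeta$ in $M,N,N^-$. Assume that $(H,M_H,\nu|_{M_H})$ is again as in §2, where $H=M_H$ is allowed.

For a smooth $\overline{\mathbb F}_\ell[M]$-module $V$, put

$$\mathrm TV=V^\zeta/(1+\zeta+\dots+\zeta^{\ell-1})V .$$

This is a smooth $M_H$-module. Write $[v]$ for the class of $v\in V^\zeta$.

Let $U$ be a unipotent subgroup normalised by $\zeta$. There is a constant $\gamma_U\in\overline{\mathbb F}_\ell^\times$ such that

$$\Big[\int_U\psi\Big]=\gamma_U\int_{U^\zeta}[\psi] \tag{6}$$

for all $\psi\in C_c^\infty(U,V)$ satisfying $\psi(\zeta x\zeta^{-1})=\zeta\psi(x)$.

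To see this, fix a $\zeta$-stable lattice $L\subset\mathfrak u$. Write the integral as a sum over $\mathfrak u/\varpi^sL$, with $s$ large and divisible by $\ell-1$. The free $\zeta$-orbits contribute zero in $\mathrm TV$. Since $\ell\neq p$, the fixed cosets form $\mathfrak u^\zeta/\varpi^sL^\zeta$. The ratio $\operatorname{vol}(\varpi^sL)/\operatorname{vol}(\varpi^sL^\zeta)$ is a power of $q$ whose class modulo $\ell$ does not depend on $s$. This proves (6).

Applying (6) to a scalar function on $N$ and its conjugates shows that, on $M_H$, the modulus characters for $G$ and $H$ agree modulo $\ell$.

**Proposition 6.** *If $V$ satisfies $\mathsf P(r,u)$ for $G$, then $\mathrm TV$ satisfies $\mathsf P(r,\gamma_N^{-1}\gamma_{N^-}^{-1}u)$ for $H$.*

*Proof.* Let $\varphi\in I(V)$ be fixed under right translation by $\zeta$. For $h\in H$ we have $\zeta\varphi(h)=\varphi(h\zeta)=\varphi(h)$. Restriction to $H$ therefore gives an $H$-equivariant map

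$$\mathrm{Br}:I(V)^\zeta\to I_H(\mathrm TV),$$

and similarly for $I^-$.

These maps are surjective. Indeed, a function in $C_c^\infty(N_H^-)$ extends to a $\zeta$-invariant function in $C_c^\infty(N^-)$, and a vector of $\mathrm TV$ lifts to $V^\zeta$. Also $H\cap PN^-=M_HN_HN_H^-$, by uniqueness of the factorisation. So the image contains all standard sections, and these generate.

For $h\in H$, apply (6) to each coefficient of $n^-\mapsto\varphi(n^-h)$. This gives

$$\mathrm{Br}(rJ\varphi)=\gamma_{N^-}\,rJ_H(\mathrm{Br}\,\varphi).$$

The analogous identity holds for $J^-$. Together with surjectivity, these identities prove the proposition. ∎

Call $\Psi\in\overline{\mathbb F}_\ell(X)^\times$ *balanced* if $\Psi(X)\Psi(\omega X)$ is constant for some $\omega\in\overline{\mathbb F}_\ell^\times$. For $c\neq0$ and $k>0$, the function $\Psi(cz^k)$ is balanced if and only if $\Psi(X)$ is.

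**Lemma 7.** *Let $\ell$ be odd and $a,b\in\overline{\mathbb F}_\ell^\times$. Then $\Phi_{a,b}$ is balanced if and only if $(ab)^2=(a/b)^2=1$.*

*Proof.* The condition says that $a^2=b^2=\pm1$. If $a^2=b^2=1$, then $\Phi_{a,b}$ is $1$ or $\big(\frac{1+X}{1-X}\big)^{\pm2}$, and $\omega=-1$ works. If $a^2=b^2=-1$, then $\Phi_{a,b}=\big(\frac{1+X^2}{1-X^2}\big)^2$, and $\omega=\sqrt{-1}$ works.

Conversely, if $\Phi_{a,b}$ is balanced, multiplication by $\omega$ interchanges its zeros and poles, with multiplicities. If exactly one of $a^2,b^2$ equals $1$, there are two simple zeros and one double pole, so this is impossible. If neither equals $1$, the poles are $\pm1$ and the set of zeros is $\{\pm\omega\}=\{\pm\omega^{-1}\}$. Then $\omega^2=-1$ and $a^2=b^2=-1$. ∎

## 7. Proof of Theorem B

### Reduction to a maximal Levi subgroup

By Lemma 1 we may pass to the simply connected cover of the simple factor. Removing a restriction of scalars divides all labels by the same number, so we may take it absolutely simple. Inner forms of type $A$ have only simply laced components. Every other classical group is the derived group of an inner form of a quasi-split unitary, symplectic or GSpin group. Supercuspidal representations of its Levi subgroups occur in restrictions of supercuspidal representations of the corresponding Levi subgroups of that inner form. By Lemma 1 again, we may take $G$ to be that inner form.

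There is then a division algebra $D$ with involution, with centre $F'$ of degree at most $2$ over $F$, and a hermitian or skew-hermitian space $\mathcal V$ over $D$, such that $G$ is $U(\mathcal V)^\circ$ or a central extension of it by $\mathbb G_m$. We have

$$M=\prod_i GL_{m_i}(D)\times G_0,\qquad \sigma=\bigotimes_i\rho_i\otimes\sigma_0,$$

where a split $SO_2$ is counted as a factor $GL_1$.

The roots of $A_M$ are among $\pm e_i\pm e_j,\pm e_i,\pm2e_i$, and $N_G(M)/M$ acts by signed permutations. An irreducible reflection group of signed permutations that is not simply laced is the full group of signed permutations on a subset of the indices. So the roots of $\Sigma$ have the stated form. For indices in that subset, the $\rho_i$ are unramified twists of a single supercuspidal representation $\rho$ of some $GL_m(D)$.

We use the following results of Bushnell–Kutzko, Sécherre and Sécherre–Stevens [BK, Se, SeSt], which hold for all $p$.

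* One has $\rho=\operatorname{c-Ind}_{\mathbf K}^{GL_m(D)}\Lambda$, with $\mathbf K$ open and compact modulo the centre. The maximal compact subgroup $\mathbf K^0$ of $\mathbf K$ is an extension of some $GL_{m'}(\mathbb F_{q'})$ by a pro-$p$ group.
* One has $\Lambda|_{\mathbf K^0}=\eta\otimes\xi$, where $\dim\eta$ is a power of $p$ and $\xi$ is an irreducible cuspidal representation of $GL_{m'}(\mathbb F_{q'})$.
* There is a field $E'$ with $F'\subset E'\subset M_m(D)$, whose residue field has order $q'^{m'}$. Its unit group lies in $\mathbf K^0$ and maps onto the torus $\mathbb F_{q'^{m'}}^\times$.
* For $\rho\otimes\rho$ in $GL_{2m}(D)$ one has $a=q'^{m'}$ and $b=1$.

So the roots $e_i-e_j$, and their Weyl conjugates $\pm e_i\pm e_j$, have the single nonzero label $f$ given by $q^f=q'^{m'}$.

To study the root on the line through $e_i$, we may assume that $M=GL_m(D)\times G_0$ is maximal in $G$. Twist $W=\rho\otimes\sigma_0$ so that its central character has finite order. We will show:

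$$Q^2\equiv(Q^*)^2\equiv1\pmod\ell\quad\text{for every odd prime }\ell\mid q^f-1. \tag{7}$$

Fix such an $\ell$ and an element $\zeta\in E'^\times$ of order $\ell$. View $\zeta$ as an element of $M$, and let $E$ be the field $F'[\zeta]$.

### Step 1: $\mathrm T\bar\rho$ is nonzero and cuspidal

The trace of $\eta(\zeta)$ is congruent to $\dim\eta$ in $\overline{\mathbb F}_\ell$, so it is nonzero. By Green's character formula [Gr], $\operatorname{tr}\xi(\zeta)$ is a nonzero integer times a sum of $d$ roots of unity of order dividing $\ell$, where $d=[\mathbb F_{q'}(\zeta):\mathbb F_{q'}]<\ell$. That sum is congruent to $d$, so it is nonzero. Hence $\operatorname{tr}\Lambda(\zeta)\ne0$.

Choose a stable lattice in $\Lambda$, and give $\rho$ the compactly induced lattice. If $\mathrm T\bar\Lambda$ were zero, all Jordan blocks of $\zeta$ on $\bar\Lambda$ would have size $\ell$. By Nakayama's lemma the lattice would be free over $\overline{\mathbb Z}_\ell[\langle\zeta\rangle]$, and the trace would vanish. So $\mathrm T\bar\Lambda\ne0$. Since $\bar\Lambda$ is a direct summand of $\bar\rho|_{\mathbf K}$, we get $\mathrm T\bar\rho\ne0$.

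A proper parabolic subgroup of $Z_{GL_m(D)}(\zeta)$ is defined by a cocharacter. Its unipotent radical is therefore $U^\zeta$, where $U$ is the radical of a proper parabolic subgroup of $GL_m(D)$ normalised by $\zeta$. For $v\in\bar\rho^{\,\zeta}$, cuspidality of $\rho$ gives $\int_{U_0}xv\,dx=0$ for a large $\zeta$-stable compact open subgroup $U_0\subset U$. By (6), $\int_{U_0^\zeta}x[v]\,dx=0$. So all proper Jacquet modules of $\mathrm T\bar\rho$ vanish.

Choose an irreducible subquotient $\tau$ of $\mathrm T\bar\rho$. It is cuspidal, and $\tau\otimes\bar\sigma_0$ is a nonzero subquotient of $\mathrm T\overline W=\mathrm T\bar\rho\otimes\bar\sigma_0$.

### Step 2: the centraliser

The group $H=Z_G(\zeta)$ is connected, because $G_{\rm der}$ is simply connected. Write $\mathcal V=\mathcal X\oplus\mathcal V_0\oplus\mathcal X^*$ according to $M$. Then $H$ preserves $\mathcal V_0=\ker(\zeta-1)$ and $\mathcal X\oplus\mathcal X^*=\operatorname{im}(\zeta-1)$.

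Let $\mathcal E$ be the $F'$-algebra generated by $\zeta$ acting on $\mathcal X\oplus\mathcal X^*$. Its images on $\mathcal X$ and on $\mathcal X^*$ are fields. So $\mathcal E$ is either their product or a field isomorphic to $E$.

*Case 1: $\mathcal E$ is a product.* Then $H$ preserves $\mathcal X$ and $\mathcal X^*$, so $H=M_H$.

*Case 2: $\mathcal E\cong E$.* The adjoint involution inverts $\zeta$, so it is nontrivial on $E$. Let $E_0$ be its fixed field. The commutant of $\mathcal E$ in $\operatorname{End}_D(\mathcal X\oplus\mathcal X^*)$ is a central simple $E$-algebra with an involution of the second kind. Over a local field such an algebra is split. Thus, up to the central $\mathbb G_m$,

$$H=\operatorname{Res}_{E_0/F}U_{2n}(E/E_0)\times U(\mathcal V_0)^\circ$$

for some $n$, and $M_H=GL_n(E)\times G_0$ is its Siegel Levi subgroup. On $M_H$, the modulus characters for $G$ and $H$ are both positive powers of $|\det|_E$.

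In both cases the hypotheses of §6 hold.

### Step 3: comparison

By Proposition 2, the reduction of $j_W$ is a nonzero multiple of $\Phi_{\bar a,\bar b}(\bar cz^k)$. We show that it is balanced.

In Case 1 it is constant, by Proposition 6 and Step 1.

In Case 2, the cuspidal representation $\tau$ of $GL_n(E)$ is the reduction of an integral supercuspidal representation $\tilde\tau$ [Vi, III.5.10]. Put $W'=\tilde\tau\otimes\sigma_0$. Then $\overline{W'}$ is a nonzero subquotient of $\mathrm T\overline W$. By Proposition 6, the reductions of $j_W$ and $j_{W'}$ are proportional.

Apply Lemma 1, and Theorem A for $SU_{2n}$ over the base field $E_0$. They show that the two parameters $Q',Q'^*$ of $W'$ are powers of $q_{E_0}$, the order of the residue field of $E_0$. Since $\zeta\in E$, we have $q_E\equiv1\pmod\ell$, and $q_E$ is $q_{E_0}$ or $q_{E_0}^2$. Hence $Q'^2\equiv(Q'^*)^2\equiv1\pmod\ell$. By Proposition 2 and Lemma 7, the reduction of $j_{W'}$ is balanced. So the reduction of $j_W$ is balanced too.

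In both cases, Lemma 7 now gives (7).

### Conclusion

Let $\lambda$ be either label of $e_i$. It is an integer by Theorem A, so $f\mid2\lambda$ if $f\le2$. If $f\ge3$ and $(q,f)\ne(2,6)$, Zsigmondy's theorem gives an odd prime $\ell$ modulo which $q$ has order $f$. Then (7) gives $f\mid2\lambda$. If $(q,f)=(2,6)$, take $\ell=7$. Then (7) gives $3\mid2\lambda$, and so $6\mid2\lambda$. ∎
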